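# Period-Doubling Hénon Maps and Non-Homeomorphic Attractors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the homeomorphism type of the global attractor of a strongly dissipative, infinitely period-doubling renormalisable Hénon-like map determines its average Jacobian. Consequently the attractors along the Feigenbaum curve of the Hénon family are, for small positive Jacobian, pairwise non-homeomorphic, and none of them is homeomorphic to the inverse limit of a logistic map.

## 1 Introduction

### 1.1 Background

Gambaudo, van Strien and Tresser [GST] showed that the period-doubling cascade of a unimodal map $f$ survives in its small planar perturbations
$$F(x,y)=(f(x)-\varepsilon(x,y),\,x).\tag{1.1}$$
The Hénon family $H_{a,b}(x,y)=(a-x^2-by,x)$ contains a curve $a=a(b)$ of infinitely renormalisable maps, issuing from the Feigenbaum parameter at $b=0$. De Carvalho, Lyubich and Martens [CLM] developed a renormalisation theory for such maps. Each has a uniquely ergodic invariant Cantor set, and its small scale behaviour is governed by the *average Jacobian* $b(F)$, the geometric mean of $|\det DF|$ over that set. Lyubich and Martens [LM] described the global attractor $\mathcal A_F$, a continuum made up of the Cantor set and the unstable manifolds of the periodic orbits. We study $\mathcal A_F$ as a topological space, forgetting both the dynamics and the embedding in the plane.

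In dimension one the role of the attractor is played by the inverse limit of the map. Ingram's problem asks whether these spaces can be homeomorphic for different parameters. Barge, Bruin and Štimac [BBS] proved that for tent maps with different slopes in $[1,2]$ they cannot. Barge and Holte [BH] showed that, at certain parameters with an attracting cycle, the Hénon attractor is homeomorphic to the quadratic inverse limit for all small $b$. There the Jacobian leaves no trace in the topology. At the Feigenbaum parameter the inverse limit is self-similar [BI], and a large class of unimodal maps share its homeomorphism type [IR]. One might expect the same along the curve $a=a(b)$, since the renormalisations of all these maps have the same limit.

The known ways of telling such maps apart concern conjugacy. Lyubich and Martens [LM, §9] proved that $b(F)$ is a conjugacy invariant, and Hazard, Martens and Tresser [HMT] found infinitely many moduli. For strange attractors, Boroński and Štimac [BoS] gave a classification up to conjugacy by kneading data. A homeomorphism between two attractors need not commute with the maps or extend to the plane, so these results say nothing about it. We know of no earlier result that recovers a continuously varying parameter of a Hénon map from the topology of its attractor.

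### 1.2 Statement of Results

We solve Ingram's problem for the strongly dissipative part of the Feigenbaum curve. Let $\mathcal I$ be the class of strongly dissipative, infinitely period-doubling renormalisable Hénon-like diffeomorphisms, specified in Section 2.3.

**Theorem 1.1.** *Let $F,G\in\mathcal I$. If $\mathcal A_F$ and $\mathcal A_G$ are homeomorphic then $b(F)=b(G)$. If some subcontinuum of $\mathcal A_F$ other than a point or an arc embeds in $\mathcal A_G$, then $\log b(F)/\log b(G)$ is an integer power of $2$.*

**Corollary 1.2.** *There is $b_0>0$ such that the attractors of the maps $H_{a(b),b}$, $0<b<b_0$, are pairwise non-homeomorphic. None of them is homeomorphic to the inverse limit of a logistic map of $[0,1]$.*

In fact we define integers $\kappa_n$ from the topology of $\mathcal A_F$ alone and prove
$$b(F)=\lim_{n\to\infty}\sigma^{\kappa_n/2^n},$$
where $\sigma=0.3995\ldots$ is the universal scaling ratio.

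The first fold of the unstable manifold of the $k$-th renormalisation lies about $b^{2^k}$ beyond the tip of the Cantor set. Each further renormalisation magnifies this by $\sigma^{-2}$, so the displacement becomes visible after $d$ steps, where $b^{2^k}\approx\sigma^{2d}$. Comparing $b^{2^k}$ with a power of $\sigma$ near the tip is the technique by which [CLM] and [HLM] detect unbounded geometry. Applied to this same fold, it gives the conjugacy invariant of [LM]. Reading the pattern of folds along an arc component is familiar from tent maps [BBS]. What is new here is a test, phrased in terms of the continuum alone, which detects the step at which the displacement becomes visible.

Section 2 recalls the renormalisation theory we need. Section 3 decomposes the attractor into *blocks*, defines the topological property of being *plain*, and introduces the folded arcs, called *hooks*, which decide it. Section 4 shows that a hook which overshoots the tip destroys plainness. Section 5 shows that blocks are plain until this can happen, and Section 6 produces the overshooting hook. Section 7 proves the results above.

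### 1.3 Open Problems

Our argument uses the fact that the attractor is built from a tree of lines. For other combinatorial types, and for strange attractors, it contains indecomposable continua, and we do not treat Ingram's problem there.

We also do not obtain a complete invariant. It would be interesting to know how the homeomorphism type varies when $b(F)$ is fixed, and whether every self-homeomorphism of $\mathcal A_F$ is isotopic to an iterate of $F$, as holds for quadratic inverse limits [BrS].

## 2 Preliminaries

### 2.1 Notations and Conventions

An *arc*, a *half-line* and a *line* are spaces homeomorphic to $[0,1]$, $[0,\infty)$ and $\mathbb R$. We write $\#E$ for the cardinality of $E$, and $\|v\|_{C^r}=\sum_{i\le r}\sup|v^{(i)}|$. The letter $C$ denotes constants independent of the renormalisation level. We drop the index of the level when it is clear.

We use the Inclination Lemma [PdM] in the following form. Suppose a $C^1$ arc ends transversally on the stable manifold of a saddle fixed point with positive unstable multiplier. Then its iterates have end subarcs converging in $C^1$ to any prescribed initial segment of the unstable branch on that side.

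### 2.2 Unimodal Maps

We normalise the period-doubling fixed point $f_*$ so that it is even, $f_*(0)=1$, and
$$f_*=\Lambda_*\circ f_*^2\circ\Lambda_*^{-1},\qquad \Lambda_*(x)=-x/\sigma .$$
It has repelling fixed points $q_*\in(0,1)$ and $p_*=\Lambda_*q_*$, and it is unimodal near $[p_*,-p_*]$.

Let $g$ be the inverse of $\Lambda_*\circ f_*$, taken on the decreasing branch of $f_*$. It maps $[p_*,-p_*]$ increasingly onto an interval $[q_*,\hat q_*]$, where $1<\hat q_*<-p_*$. It fixes $1$ with multiplier $\sigma^2$. A second fixed point would produce a wandering interval for $f_*$, which is impossible [dMvS], so $1$ attracts all of $[p_*,-p_*]$.

The Koenigs coordinate $u$ of $g$ is therefore an increasing analytic diffeomorphism on a neighbourhood of $[p_*,-p_*]$. After multiplying it by a positive constant we have
$$u(\Lambda_*f_*(x))=\sigma^{-2}u(x),\qquad u(f_*(y))=-y^2.\tag{2.1}$$
The first identity holds near $[q_*,\hat q_*]$. The second follows because $w=u\circ f_*$ is analytic and satisfies $w\circ\Lambda_*=\sigma^{-2}w$. In particular
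$$u(q_*)=-\sigma^2p_*^2,\qquad u(\hat q_*)=\sigma^2u(-p_*).\tag{2.2}$$

### 2.3 Hénon-like Maps

Let $F(x,y)=(\phi(x,y),x)$ be a diffeomorphism of the form (1.1) on a box $B=I\times I^v$, with $I\subset\operatorname{int}I^v$. Its renormalisation is $\mathcal RF=\Psi^{-1}F^2\Psi$, where the *scope map* $\Psi$ is given by
$$\Psi^{-1}(x,y)=(\Lambda\phi(x,y),\Lambda y).$$
Here $\Lambda$ is an orientation reversing affine map, and $\phi$ is restricted to the region where it decreases in $x$. With $\ell=\Lambda^{-1}$, the first coordinate of $\mathcal RF(x,y)$ is
$$\Lambda\phi\big(\phi(\ell x,\zeta),\ell x\big),\quad\text{where }\phi(\zeta,\ell y)=\ell x.\tag{2.3}$$
A *vertical curve* is a graph $x=\xi(y)$ over $I^v$.

**Definition 2.1.** The map $F$ is in *standard position* if the following hold.

- **(S-1)** It has saddle fixed points $p$ and $q$, with positive and negative unstable multiplier respectively. Their local stable manifolds $W$ and $V_0$ are vertical curves.
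- **(S-2)** There are disjoint vertical curves, in order from left to right,
$$W,\ \dots,\ V_2,\ V_1,\ V_0,\ \hat V_2,\ \hat V_3,\ \dots,\ \hat W,$$
with $V_j\to W$ and $\hat V_j\to\hat W$. They satisfy $F^{-1}W=W\cup\hat W$, $F^{-1}V_0=V_1\cup V_0$, and $F^{-1}V_j=V_{j+1}\cup\hat V_{j+1}$ for $j\ge1$. In each case the points between the two preimages are those mapped to the right of the curve.
- **(S-3)** $F(B)$ lies strictly to the left of $\hat V_2$.
- **(S-4)** Let $S$ be the closed strip between $W$ and $\hat W$. Let $A_0$ be that between $V_0$ and $\hat V_2$, and $A_j$, $j\ge1$, that between $V_j$ and $V_{j-1}$. Then $\Psi$ maps the strip $S$ of $\mathcal RF$ onto the part of $A_0$ between two horizontal lines, and this part contains $F(A_1)$. The objects $W,\hat W,p$ of $\mathcal RF$ are sent into $V_0,\hat V_2,q$.

Let $\hat A_j$ be the strip between $\hat V_j$ and $\hat V_{j+1}$. Then $F(S)\subset S$ and
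$$F(A_0)\subset A_1,\qquad F(A_j)\subset A_{j-1}\ \ (j\ge1),\qquad F(\hat A_j)\subset A_j\ \ (j\ge2).\tag{2.4}$$
The same inclusions hold for the open strips. Within $S$,
$$F^{-t}(V_0)=V_0\cup\dots\cup V_t\cup\hat V_2\cup\dots\cup\hat V_t.\tag{2.5}$$
Put $D=A_0\cup A_1$. The *attractor* and its *core* are
$$\mathcal A_F=\bigcap_{t\ge0}F^t(S),\qquad K=\bigcap_{t\ge0}F^t(D).$$
The global attracting set of [LM] differs from $\mathcal A_F$ only by an arc of $W^u(p)$ attached at $p$. By Proposition 3.1 below, this does not change the homeomorphism type.

We write $F_n=\mathcal R^nF=(\phi_n,x)$, and give the index $n$ to all objects of $F_n$, which we say are at *level* $n$. Put $\Psi_{k,n}=\Psi_k\circ\dots\circ\Psi_{n-1}$.

**Theorem 2.2** (see [CLM], [LM]). *Let $F$ be an infinitely renormalisable diffeomorphism (1.1) in the analytic class of [CLM], with $\varepsilon$ sufficiently small, and let $b=b(F)\in(0,1)$. Then:*

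1. *every $F_n$ is in standard position;*
2. *$\Lambda_n\to\Lambda_*$, and $\phi_n(x,y)\to f_*(x)$ in every $C^r$ norm;*
3. *$C^{-1}b^{2^n}\le-\partial_y\phi_n\le Cb^{2^n}$ for all large $n$;*
4. *$\max_t\operatorname{diam}F^t\Psi_{0,n}(K_n)\to0$.*

Item 2 is [CLM, Theorem 4.1 and Lemma 7.4], up to one affine change of normalisation. Item 3 is contained in [CLM, Theorem 7.9] and its proof, and item 4 follows from [CLM, Lemma 5.1].

For item 1, the $F_n$ are uniformly close to a compact family of renormalisable unimodal maps. For those maps the curves of (S-2) are the vertical lines through the two fixed points and their preimages. They persist by the graph transform of [LM, §3].

We let $\mathcal I$ denote the class of these maps. Only items 1–4 will be used.

**Remark 2.3.** As in [CLM, §3.2], the boxes are taken wide enough to contain $W$ and $\hat W$. They may also be taken tall. Indeed (2.3) defines $F_{n+1}$ on a box higher than that of $F_n$ by the factor $|\Lambda_n'|$. Items 2 and 3 carry over, since $\partial_y\phi_{n+1}$ is a product of two values of $\partial_y\phi_n$ and a negative factor of size comparable to $1$. The attractors are unaffected.

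For large $n$ we therefore use one box. We take $I$ to be a neighbourhood of $[p_*,-p_*]$ so small that $u$ is defined near $I\cup f_*(I)$. We take $I^v=[-h,h]$ with $h^2>u(-p_*)+p_*^2$ and $I\subset\operatorname{int}I^v$.

### 2.4 The Deep Levels

Fix $F\in\mathcal I$ and let $n$ be large. Put $\varepsilon_n=\|\partial_y\phi_n\|_{C^2}$. For each $r>2$ we have the interpolation inequality $\|v\|_{C^2}\le C_r\|v\|_{C^0}^{1-2/r}\|v\|_{C^r}^{2/r}$. With items 2 and 3 it gives
$$\varepsilon_n\le b^{(1-o(1))2^n}.\tag{2.6}$$

**Flat curves.** Call a graph $x=\xi(y)$ *flat* if $\xi'$ and $\xi''$ are $O(\varepsilon_n)$. Suppose such a graph stays a definite distance to the left of $x=1$. Its preimage under $F_n$ is given by $\phi_n(x,y)-\xi(x)=0$. There the $x$-derivative of the left side is bounded away from zero, while its first and second derivatives involving $y$ are $O(\varepsilon_n)$. By implicit differentiation the preimage consists of flat vertical curves. The constant in this bound does not depend on the curve we started with.

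Hence all curves in (S-2) are flat, uniformly in $j$: the curves $W$ and $V_0$ are limits of such pull-backs, and the others are pull-backs of these. As $n\to\infty$ the curves $W,V_1,V_0,\hat V_2$ tend to the lines $x=p_*,-q_*,q_*,\hat q_*$.

**The trap.** Put
$$T_n=\Psi_n(D_{n+1})\cup F_n\Psi_n(D_{n+1}).$$
This set is compact, forward invariant and disjoint from $V_0$. By (2.4) at levels $n$ and $n+1$, every point of $S_n$ which is on none of the curves of (S-2) eventually enters $T_n$.

The set $\Psi_n(D_{n+1})$ contains a fixed open neighbourhood $O$ of $(1,0)$. Fix $r_0>0$ with $(f_*(y),y)\in O$ for $|y|\le r_0$. Then
$$F_n(\{|x|\le r_0\})\subset O\subset T_n\cap\operatorname{int}A_0.\tag{2.7}$$

**Horizontal vectors.** Fix $\mu>0$ with $|f_*'|\ge2\mu$ on $I\setminus(-r_0,r_0)$. Call a tangent vector *horizontal* if $|dx|\ge\mu|dy|$. For large $n$:

- $DF_n$ preserves horizontality at points with $|x|\ge r_0$;
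- the unstable manifolds are horizontal near $p$ and $q$;
- along a horizontal arc, $x-\xi(y)$ is strictly monotone for every flat $\xi$.

## 3 Blocks and Plainness

### 3.1 Blocks of the Attractor

Let $R_n$ be the branch of $W^u(p_n)$ which enters $S_n$, including $p_n$. Write $\mathcal A_n=\mathcal A_{F_n}$. The following is a form of [LM, Theorem 4.1]. We prove the details we need.

**Proposition 3.1.** *For every $n$ we have $\mathcal A_n=R_n\sqcup K_n$. The set $R_n$ is a half-line, open and dense in $\mathcal A_n$, and*
$$K_n\cap A_0=\Psi_n\mathcal A_{n+1},\qquad K_n\cap A_1=F_n\Psi_n\mathcal A_{n+1},\qquad K_n\cap V_0=\{q_n\}.$$

*Proof.* A point of $\mathcal A_n$ has a backward orbit in $S$, which lies to the left of $\hat V_2$ by (S-3). If this orbit leaves $D$, then by (2.4) it either stays in $W$ or passes through the strips $A_j$ with $j\to\infty$. In both cases it converges to $p$. This gives the decomposition.

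By the same argument, the backward orbit of a point of $\mathcal A_n$ near $p$ stays near $p$. So a short initial segment of $R_n$ is open in $\mathcal A_n$. Its iterates exhaust $R_n$, which is therefore a half-line and is open in $\mathcal A_n$.

No point of $K_n$ lies on $V_1$, because its preimage would lie on $V_2$ or $\hat V_2$. Hence a point of $K_n\cap V_0$ has its whole backward orbit in $V_0$ and equals $q$. All other backward orbits in $D$ alternate between $A_0$ and $A_1$, and (S-4) gives the formulas. Thus
$$K_n=L_n\sqcup K_n^+\sqcup K_n^-,\qquad K_n^+=\Psi_nK_{n+1},\quad K_n^-=F_nK_n^+,$$
where $L_n=W^u(q_n)$ consists of two copies of $R_{n+1}$ joined at $q_n$.

The half-line $R_n$ meets $W^s(q_n)$ without being contained in it. By the Hartman–Grobman theorem and invariance, it accumulates on all of $L_n$. Applying this at each level, $\overline{R_n}$ contains every copy of $L_j$, $j\ge n$, in $K_n$. Any other point of $K_n$ lies in a nested sequence of copies of $K_j$, whose diameters tend to zero. So $R_n$ is dense. ∎

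The sets $F^t\Psi_{0,n}(K_n)$, $0\le t<2^n$, are the *blocks of depth $n$*. They are permuted cyclically by $F$. Each block has the form $K=L\sqcup K'\sqcup K''$, where $K'$ and $K''$ are blocks, called its *children*. The line $L$ is open in $K$, and its two ends accumulate exactly on $K'$ and on $K''$.

**Lemma 3.2.** *A non-degenerate subcontinuum of $\mathcal A_F$ is an arc, a block, or a half-line together with the block on which it accumulates. Every arc lies in $R_0$ or in the line of a block. If $G\in\mathcal I$, every embedding of a block of $\mathcal A_F$ into $\mathcal A_G$ has a block as its image, and sends line to line and children to children.*

*Proof.* Let $Z$ be a non-degenerate subcontinuum missing $R_0$. Since blocks shrink, there is a deepest block $K$ containing $Z$, and $Z$ meets its line $L$. Every point of $L$ separates $K$ into two parts, one containing each child. So $Z\cap L$ is an interval. Moreover $Z$ meets a child exactly when this interval is unbounded in that direction, and then $Z$ contains the child. The case where $Z$ meets $R_0$ is the same.

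This gives the three types. The last two are not arcs, since they have a non-degenerate nowhere dense subcontinuum. The statement about arcs follows.

It follows in turn that the points of $Z$ which have an arc as a neighbourhood in $Z$ are exactly those of the interval. The remaining points form zero, two or one components in the three cases. This distinguishes blocks topologically, and identifies their lines and children. ∎

### 3.2 Gates

Stable manifolds are not part of the attractor. We replace them by the following intrinsic notion.

**Definition 3.3.** A *gate* in a compact metric space $X$ is a compact set $\Sigma=\theta^{-1}(0)$, where $\theta$ is a continuous real function on an open subset of $X$ which is injective on every arc in its domain. An *excursion* from $\Sigma$ is an arc which meets $\Sigma$ exactly in its endpoints. Given a second gate $\Sigma'$, the *weight* of an arc is the number of its points in $\Sigma'$.

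**Lemma 3.4.** *Let $\Sigma$ be a gate. Let $\gamma_i,\gamma\colon[0,1]\to X$ be injective paths with $\gamma_i\to\gamma$ uniformly and $\gamma(0),\gamma(1)\notin\Sigma$. Then $\#\gamma_i^{-1}(\Sigma)=\#\gamma^{-1}(\Sigma)<\infty$ for all large $i$.*

*Proof.* Near each point of the compact set $\gamma^{-1}(\Sigma)$ the function $\theta\circ\gamma$ is strictly monotone. So the set is finite. On a small interval around each of its points, $\theta\circ\gamma_i$ is strictly monotone and changes sign for large $i$. Outside these intervals $\gamma_i$ misses $\Sigma$, by compactness. ∎

**Definition 3.5.** Let $K\subsetneq X$ be blocks, and let $L$ be the line of $K$. We call $K$ *plain in $X$* if the following holds for each child $K'$ of $K$, with line $L'$, and all $w\in L$, $w'\in L'$. There are disjoint gates $\Sigma,\Sigma'$ in $X$ and a neighbourhood $N$ of $K$ in $X$ such that

1. $\Sigma\cap K=\{w\}$ and $\Sigma'\cap K'=\{w'\}$;
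2. no arc in $N$ contains three excursions from $\Sigma$ of the same positive weight.

The *folding depth* $\kappa(X)$ is the least $d\ge1$ such that some block $d$ generations below $X$ is not plain in $X$, or $\infty$ if there is none.

By Lemma 3.2, $\kappa(X)$ depends only on the homeomorphism type of $X$. All blocks of depth $n$ are homeomorphic to $K_n$, and we put $\kappa_n(F)=\kappa(K_n)$.

### 3.3 The Construction

From here to the end of Section 6, $k$ is large and $X=K_{k-1}$. Terms $o(1)$ tend to zero as $k\to\infty$, uniformly in the level $n\ge k$ and in the curves concerned. Put
$$Y_n=S_n\cap\Psi_{k-1,n}^{-1}(X).$$
Then $Y_k=\mathcal A_k$ and $Y_{n+1}=S_{n+1}\cap\Psi_n^{-1}(Y_n)$. The set $Y_n$ is compact, is forward invariant under $F_n$, and contains $\mathcal A_n$.

We identify $Y_n$ with its image in $X$. Then $K_n$ is a block $n-k+1$ generations below $X$, and $Y_n\cap\operatorname{int}S_n$ is an open neighbourhood of it. We say *level $n$ is plain* if $K_n$ is plain in $X$.

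The homeomorphism $F_{k-1}|X$ permutes each generation cyclically. So to test plainness of a whole generation it suffices to consider $K_n$ and its child $K_n^+$.

The *curve with profile $U$* is $\{(x,y):u(x)=U(y)\}$. Define
$$P_n\eta(y)=u\big(\phi_n(y,\eta(y))\big),\qquad \mathcal T_nU(y)=u\Big(\Lambda_n\phi_n\big(u^{-1}U(\ell_ny),\ell_ny\big)\Big).$$
The map $F_n$ sends the graph $y=\eta(x)$ to the curve with profile $P_n\eta$. The map $\Psi_n^{-1}$ sends a curve in $A_0$ with profile $U$ to the curve with profile $\mathcal T_nU$.

Our reference profile is $\bar U_n=P_n0$, defined on $I$. By (2.1), $\bar U_n=-y^2+o(1)$ in $C^2$. For $x\in\ell_nI$, let $\zeta_n(x)>0$ be the solution of $\phi_n(\zeta,\ell_n0)=x$.

**Definition 3.6.** A *hook* at level $n$ is an arc in $S_n$ with a smooth profile $U$ on an interval $J$, which meets $W$ exactly in its endpoints. If $J\subset I$, its *deviation* is $v=U-\bar U_n$. It is then *$d$-close* if $\|v\|_{C^1}\le d$.

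**Lemma 3.7** (Key Lemma). *Let $r\in\{1,2\}$. Let $U$ range over a $C^r$-bounded set of profiles of curves in $A_0$. Let $\eta$ range over a $C^r$-bounded set of functions from subintervals of $\ell_nI$ to $I$. Then, wherever both sides are defined:*

1. *$\mathcal T_nU=\sigma^{-2}U\circ\ell_n+o(1)$ in $C^r$;*
2. *$\mathcal T_nU-\bar U_{n+1}=\alpha\cdot(U-P_n\zeta_n)\circ\ell_n$, where $\alpha=\sigma^{-2}+o(1)$ in $C^r$;*
3. *$P_n\eta-P_n\zeta_n=\beta\cdot(\zeta_n-\eta)$, where $\beta\ge C^{-1}b^{2^n}$ and $\|\beta\|_{C^r}\le C\varepsilon_n$.*

*Proof.* Put $\Theta_n(t,y)=u(\Lambda_n\phi_n(u^{-1}t,\ell_ny))$, so that $\mathcal T_nU(y)=\Theta_n(U(\ell_ny),y)$. By (2.1), $\Theta_n\to\sigma^{-2}t$ in $C^3$. This gives item 1.

Formula (2.3) says exactly that $\bar U_{n+1}=\mathcal T_nP_n\zeta_n$. So item 2 holds with $\alpha$ the average of $\partial_t\Theta_n$ over the segment between the two arguments.

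Item 3 holds with $\beta$ the average of $-(u'\circ\phi_n)\,\partial_y\phi_n$ over the segment from $(y,\eta(y))$ to $(y,\zeta_n(y))$. The bounds follow from Theorem 2.2. ∎

Taking $\eta=0$ in item 3, we see that $\Psi_n^{-1}$ transforms a deviation $v$ into
$$\alpha\cdot(v+e_n)\circ\ell_n,\qquad e_n=\bar U_n-P_n\zeta_n,\quad\|e_n\|_{C^2}\le C\varepsilon_n.\tag{3.1}$$

**Lemma 3.8.** *There is $\delta>0$ such that the following hold for every $d$-close hook $\gamma$ at a large level $n$, with $d\le\delta$.*

1. *It is horizontal outside $T_n$, misses $\hat V_2$, and crosses each $V_j$ transversally in exactly two points. So it consists of its endpoints, a central piece $\gamma_0\subset A_0$, and two pieces $\gamma_j^\pm$ crossing each $A_j$, $j\ge1$.*
2. *The arcs $\Psi_n^{-1}\gamma_0$ and $\Psi_n^{-1}F_n^j\gamma_j^\pm$ are hooks at level $n+1$. They are $(\sigma^{-2}+o(1))(d+C\varepsilon_n)$-close.*

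We call the hooks in item 2 the *successors* of $\gamma$.

*Proof.* For small $\delta$ the hook is $C^1$-close to the curve $x=f_*(y)$. So its points with $|y|\le r_0$ lie in $O$, and it is horizontal where $|y|\ge r_0$. A horizontal arc meets $W$ at most once. Hence $\gamma$ consists of an arc in $O$ and two horizontal arcs joining it to $W$. Item 1 follows.

The strips $A_j$, $j\ge2$, avoid $|x|\le r_0$. So $F_n^{j-1}\gamma_j^\pm$ is a horizontal arc crossing $A_1$, that is, a graph $y=\eta(x)$ with $|\eta'|\le1/\mu$. Its image has profile $P_n\eta$.

This image and $\gamma_0$ both lie in $A_0$ and meet $V_0$ exactly in their endpoints. Their ranges of $y$ are close to $[-q_*,q_*]$. By (S-4) their preimages under $\Psi_n$ are hooks, with domains close to $[p_*,-p_*]$ and hence contained in $I$. The estimate follows from (3.1) for $\gamma_0$, and from Lemma 3.7 for the others. ∎

The half-line $R_n$ starts out horizontally, so it has a first subarc $\rho_n$ crossing $A_1$, and
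$$R_n=\{p_n\}\cup\bigcup_{t\in\mathbb Z}F_n^t\rho_n.$$
As above, $\Psi_n^{-1}F_n\rho_n$ is a hook in $Y_{n+1}$. We call it the *primary hook* of level $n+1$.

**Lemma 3.9.** *The deviation $v$ of the primary hook of level $n+1$ satisfies $v\ge C^{-1}b^{2^n}$ and $\|v\|_{C^2}\le C\varepsilon_n$.*

*Proof.* Write $\rho_n$ as a graph $y=\eta(x)$. The image of a horizontal graph $y=\eta_0(x)$ in $A_j$, $j\ge2$, is the graph of the inverse $\eta_1$ of the function $x\mapsto\phi_n(x,\eta_0(x))$. Differentiating twice gives
$$\sup|\eta_1''|\le C+C\varepsilon_n\sup|\eta_0''|.$$
Iterating this from the local unstable manifold bounds $\eta$ in $C^2$, independently of $n$.

The preimage of $\rho_n$ lies in $A_2$, so $\eta\le-q_*+o(1)$, while $\zeta_n>0$. Items 2 and 3 of Lemma 3.7 now give both estimates. ∎

## 4 Overshooting Destroys Plainness

**Definition 4.1.** A hook with profile $U$ *overshoots* if $U''\le-1$, it meets $\hat V_2$, and it misses $\hat W$.

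We first compare an arbitrary gate through $q$ with the curve $V_0$.

**Lemma 4.2.** *Let $\Sigma$ be a gate in $Y_n$ with $\Sigma\cap K_n=\{q\}$. For every sufficiently small open disc $Q$ about $q$ there is a neighbourhood $N$ of $K_n$ in $Y_n$, with $N\cap(\Sigma\cup V_0)\subset Q$, which has the following property.*

*Let $M\subset N$ be an arc with endpoints outside $\overline Q$, such that between any two points of $M\cap V_0$ it contains a point of $T_n$. Then each component of $M\cap Q$ which meets $\Sigma\cup V_0$ contains exactly one point of $\Sigma$ and one of $V_0$. Its ends lie on opposite sides of $V_0$.*

*Proof.* Let $\theta$ define $\Sigma$. For small $Q$, the set $\overline Q$ misses $T_n$ and $\theta$ is defined on $Y_n\cap\overline Q$. Also $K_n\cap\overline Q$ is an arc of $L_n$ which meets $\partial Q$ only in its endpoints $w^\pm$, and these lie on opposite sides of $V_0$. Since $\theta$ is injective on this arc and vanishes at $q$, we may assume $\theta(w^-)<-c$ and $\theta(w^+)>c$ for some $c>0$.

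Both $\Sigma$ and $V_0$ meet $K_n$ only in $q$. By compactness we can therefore choose $N$ with two properties:

- $N\cap(\Sigma\cup V_0)\subset Q\cap\{|\theta|<c\}$;
- each point of $N\cap\partial Q$ either has $\theta>c$ and lies on the side of $w^+$, or has $\theta<-c$ and lies on the side of $w^-$.

The closure of a component of $M\cap Q$ is an arc with ends on $\partial Q$, along which $\theta$ is strictly monotone. If it meets $\Sigma\cup V_0$, it must have one end of each kind. So it meets $\Sigma$ exactly once and $V_0$ at least once. It misses $T_n$, so it cannot meet $V_0$ twice. ∎

Call a smooth arc in $S_n$ *simple* if it satisfies three conditions: it meets $W$ exactly in its endpoints, and transversally there; it misses $\hat V_2$; and it meets each $V_j$, $j\ge0$, in exactly two points. The next lemma says that a gate cannot distinguish between simple arcs in the long run.

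**Lemma 4.3.** *Let $\Sigma$ be a gate in $Y_n$ with $\Sigma\cap K_n=\{q\}$ and $p\notin\Sigma$. There is an integer $c$ such that every simple arc $\gamma\subset Y_n$ satisfies*
$$\#(F_n^s\gamma\cap\Sigma)=2s+c\quad\text{for all sufficiently large }s.$$

*Proof.* Take $Q$ and $N$ from Lemma 4.2, and fix $i\ge1$ with $Y_n\cap F_n^i(D)\subset N$. Let $e$ be the image under $F_n^i$ of the point of $\rho_n$ with $x=0$. By (2.7), $e\in T_n\cap N$, so $e\notin\overline Q\cup\Sigma$. The segment $[p,e]$ of $R_n$ crosses $V_0$ transversally in exactly $i$ points. Put $c_0=\#([p,e]\cap\Sigma)$.

The points of $\gamma\cap V_j$ occur along $\gamma$ in the order
$$\dots,a_1^-,a_0^-,a_0^+,a_1^+,\dots,$$
where $a_j^\pm\in V_j$. By (2.5), $F_n^s\gamma$ meets $V_0$ exactly in the $2(s+1)$ points $F_n^sa_j^\pm$, $j\le s$.

For large $s$, any two consecutive ones are separated by a point of $T_n$. Indeed, for $1\le j\le s$ the arc $F_n^{j-1}[a_j^\pm,a_{j-1}^\pm]$ crosses $A_1$, so (2.7) applies to one of its points. The interior of $[a_0^-,a_0^+]$ lies on none of the curves of (S-2), so any chosen point of it eventually enters $T_n$.

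By the Inclination Lemma, $F_n^s\gamma$ has two disjoint end subarcs which converge in $C^1$ to $[p,e]$. For large $s$ each of them meets $V_0$ in $i$ points. By Lemma 3.4, each meets $\Sigma$ in $c_0$ points.

Let $M$ be the remaining middle arc. Its endpoints tend to $e$, so they lie outside $\overline Q$. It is contained in $F_n^s[a_j^-,a_j^+]$ with $j=s-i+1$. The arc $[a_j^-,a_j^+]$ lies between $V_j$ and $\hat V_2$, so $F_n^{j-1}$ maps it into $D$. Hence $M\subset Y_n\cap F_n^i(D)\subset N$, and Lemma 4.2 gives
$$\#(M\cap\Sigma)=\#(M\cap V_0)=2(s+1)-2i.$$
So $c=2c_0+2-2i$, which does not depend on $\gamma$. ∎

**Proposition 4.4.** *For large $k$, if $Y_m$ contains an overshooting hook then level $m$ is not plain.*

*Proof.* Let $\Gamma$ be the hook and $U$ its profile. For a flat vertical curve $\xi$ the function $U-u\circ\xi$ is strictly concave. Hence
$$\Gamma\text{ meets a flat vertical curve in at most two points, and transversally if in two.}\tag{4.1}$$

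Suppose level $m$ is plain. Take $\Sigma,\Sigma'$ and a neighbourhood $N_0$ from Definition 3.5, for $w=q_m$ and $w'=\Psi_mq_{m+1}$. Take $Q$ and $N\subset N_0$ from Lemma 4.2, with $Q$ disjoint from $\Sigma'$.

Let $\Delta$ be a subarc of $\Gamma$ with one endpoint in the interior of each of the two pieces crossing $A_3$. Since $\Gamma$ misses $\hat W$, the arc $\Delta$ meets only finitely many of the curves of (S-2), each at most twice. All its other points eventually enter $T_m$, and some iterate of $\Delta$ lies in $D$. So for all large $t$ the arc $M=F_m^t\Delta$ satisfies the hypotheses of Lemma 4.2. There are two cases.

*Case 1: $\Gamma$ meets $\hat V_2$ in a single point $z$.* Near $z$ the hook lies in $A_0$. By (2.4), near $F_m^tz\in V_0$ the arc $M$ lies on one side of $V_0$. But the component of $M\cap Q$ through this point meets $V_0$ only once and has its ends on opposite sides. This is a contradiction.

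*Case 2: $\Gamma$ meets $\hat V_2$ in two points.* By (4.1), $\Delta$ has two subarcs crossing $A_0$ and two crossing $A_2$, all transverse to the sides of these strips. Call them $\Delta_1,\dots,\Delta_4$. Then $F_m\Delta_i$ crosses $A_1$, and we may define
$$\gamma_i=\Psi_m^{-1}F_m^2\Delta_i\subset Y_{m+1}.$$

We claim that each $\gamma_i$ is simple. It meets $W_{m+1}$ exactly in its endpoints, and transversally. It lies in $\Psi_m^{-1}F_m(A_1)$, which is within $o(1)$ of the curve $x=f_*(y)$. So it misses the curve $\hat V_2$ of level $m+1$.

Now let $V$ be one of the curves $V_j$, $j\ge0$, of level $m+1$. Then $\Psi_mV$ is a flat graph lying in $\{x\le g(q_*)+o(1)\}$, and $g(q_*)<1$. By Section 2.4 its preimage under $F_m$ consists of two flat vertical curves in $A_1$. So its preimage under $F_m^2$ consists of two flat vertical curves in $A_0$ and two in $A_2$. Each of these is met by both arcs $\Delta_i$ which cross its strip. By (4.1) it is met exactly once by each. Thus $\gamma_i$ meets $V$ exactly twice, which proves the claim.

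The gate $\Sigma'$ restricts to a gate in $Y_{m+1}$. It meets $K_{m+1}$ only in $q_{m+1}$, and it misses $p_{m+1}$ because $\Psi_mp_{m+1}=q_m\in\Sigma$. By Lemma 4.3, for large $s$ the four arcs
$$F_m^{2s+2}\Delta_i=\Psi_mF_{m+1}^s\gamma_i$$
all have weight $2s+c>0$.

Each of them joins two consecutive points of $M\cap V_0$, where $t=2s+2$. By Lemma 4.2, moving its endpoints along $M$ inside $Q$ turns it into an excursion from $\Sigma$. This does not change its weight, since $Q$ misses $\Sigma'$. So $M\subset N_0$ contains four excursions of the same positive weight, again a contradiction. ∎

## 5 A Condition for Plainness

Define $\chi>0$ by
$$b=\sigma^{2\chi}.$$

**Proposition 5.1.** *Let $0<\epsilon<1$. For all large $k$, level $m$ is plain whenever*
$$0\le m-k\le(1-\epsilon)\chi2^k.$$

We first describe the sets $Y_n$ in this range.

**Lemma 5.2.** *Let $m$ be as in Proposition 5.1 and $k\le n\le m+1$. There is a family $\mathcal H_n$ of $\delta$-close hooks such that*
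$$Y_n=\mathcal A_n\cup\bigcup_{\gamma\in\mathcal H_n}\bigcup_{t\ge0}F_n^t\gamma.$$
*Here $\mathcal H_k$ is empty, and $\mathcal H_{n+1}$ consists of the primary hook and the successors of the hooks in $\mathcal H_n$.*

*Proof.* We argue by induction on $n$. By Lemmas 3.8 and 3.9 the hooks of $\mathcal H_n$ are $d_n$-close, where $d_k=0$ and
$$d_{n+1}\le(\sigma^{-2}+o(1))(d_n+C\varepsilon_n),$$
as long as $d_n\le\delta$. By (2.6),
$$d_n\le(\sigma^{-2}+o(1))^{n-k}\,b^{(1-o(1))2^k}\le b^{(\epsilon-o(1))2^k}$$
for $n\le m+1$. This is less than $\delta$ for large $k$.

Let $\gamma\in\mathcal H_n$. By (2.5), $V_0$ cuts $F_n^t\gamma$ transversally into the following arcs: two end arcs to the left of $V_0$, the arc $F_n^t\gamma_0$, and the arcs $F_n^t\gamma_j^\pm$ with $1\le j\le t$. We count $\gamma_0$ as the case $j=0$. The arcs with $t-j$ odd lie in $A_1$. Those with $t-j=2s$ lie in $A_0$ and have the form
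$$\Psi_nF_{n+1}^s\gamma',\tag{5.1}$$
where $\gamma'$ is the corresponding successor.

Similarly $R_n\cap A_0$ is the union of the arcs $F_n^{2s+1}\rho_n$, $s\ge0$. These have the form (5.1) with $\gamma'$ the primary hook. Finally $K_n\cap A_0=\Psi_n\mathcal A_{n+1}$. Applying $\Psi_n^{-1}$ to $Y_n\cap A_0$ gives the formula at level $n+1$. ∎

*Proof of Proposition 5.1.* Let $n\in\{m,m+1\}$. We begin with two observations.

First, every arc in $Y_n\setminus W$ lies in $K_n$, in $R_n$, or in a single arc $F_n^t\gamma$. Indeed, by Lemma 3.2 two arcs of $X$ which intersect lie in one line. The sets $R_n$ and $F_n^t\gamma$ are subintervals of lines, and they can only be left through their endpoints, which are on $W$.

Second, $R_n$, $L_n$ and the arcs $F_n^t\gamma$ are horizontal outside $T_n$. To see this, follow a point outside $T_n$ backwards until it reaches $\gamma$ or comes near $p$ or $q$. This piece of orbit avoids $T_n$, so the curve is horizontal at its start. By (2.7) it avoids $|x|\le r_0$ before its last point, so horizontality is preserved along it. The rest of $Y_n$, namely $K_n^\pm$, lies in $T_n$.

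Write $V_0$ as $x=\xi_n(y)$ and put $\theta_n=x-\xi_n(y)$. Choose $c>0$ so small that the band $E_n=\{|\theta_n|\le c\}$ lies in $D_n\setminus T_n$ for both values of $n$. By the two observations, $\theta_n$ is injective on every arc in $Y_n\cap E_n$. Also $Y_n\subset I\times I$, so $Y_n\cap E_n$ lies in the interior of $S_n$. Hence each set $Y_n\cap\{\theta_n=c'\}$ with $|c'|<c$ is a gate in $X$.

Each component of the intersection of $E_n$ with $R_n$, $L_n$ or $F_n^t\gamma$ crosses $E_n$ from one side to the other. It therefore meets $V_0$, and each of these gates, exactly once. In particular each gate meets $K_n$ in a single point.

Now let $w\in L_m$ and $w'\in\Psi_mL_{m+1}$. The iterate of $F_{k-1}$ which acts as $F_m^2$ is a homeomorphism of $X$ preserving $K_m$ and $K_m^+$. Its backward iterates send $w$ towards $q_m$ and $w'$ towards $\Psi_mq_{m+1}$. So we may assume that $w$ lies on one of our gates $\Sigma$ of level $m$, and $w'$ on one of our gates $\Sigma'$ of level $m+1$.

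Then item 1 of Definition 3.5 holds. Moreover $\Sigma'\subset\Psi_m(D_{m+1})$, so $\Sigma'$ misses $E_m$ and $A_1$. In particular the two gates are disjoint.

Take $N=Y_m\cap\operatorname{int}S_m$. An arc in $K_m$ contains no excursion from $\Sigma$. So it remains to consider $R_m$ and the arcs $F_m^t\gamma$. Their excursions from $\Sigma$ differ only inside $E_m$ from the arcs between consecutive points of $V_0$, and have the same weights.

The arcs in $A_1$ have weight zero. An arc of the form (5.1) has weight
$$\#(F_{m+1}^s\gamma'\cap V_0)=2(s+1),$$
where $V_0$ is taken at level $m+1$. In $R_m$ each value of $s$ occurs once. In $F_m^t\gamma$ it occurs at most twice, since $s$ determines $j=t-2s$. So no positive weight occurs three times. ∎

## 6 Construction of an Overshooting Hook

**Proposition 6.1.** *For all large $k$ there is $m$, with $m-k=(1+o(1))\chi2^k$, such that $Y_m$ contains an overshooting hook.*

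*Proof.* Let $\Gamma_{k+1}$ be the primary hook of level $k+1$. Let $v_n$ denote the deviation of $\Gamma_n$. As long as $\|v_n\|_{C^2}\le\delta$, let $\Gamma_{n+1}\subset Y_{n+1}$ be the successor coming from the central piece of $\Gamma_n$. Put
$$\lambda_n=\min v_n,\qquad \nu_n=\sup|v_n'|+\sup|v_n''|.$$
By Lemma 3.9 and (2.6),
$$\lambda_{k+1}\ge C^{-1}b^{2^k},\qquad\|v_{k+1}\|_{C^2}\le b^{(1-o(1))2^k}.\tag{6.1}$$

For $n\ge k+1$, (2.6) gives $\|e_n\|_{C^2}\le b^{(2-o(1))2^k}=o(\lambda_{k+1})$. We now apply (3.1) inductively, using $|\ell_n'|=\sigma+o(1)$ and $\sup|v_n|\le\lambda_n+|I|\nu_n$. This gives
$$\begin{aligned}
\lambda_{n+1}&\ge(\sigma^{-2}-o(1))\lambda_n,\\
\|v_{n+1}\|_{C^2}&\le(\sigma^{-2}+o(1))\|v_n\|_{C^2},\\
\nu_{n+1}&\le(\sigma^{-1}+o(1))\nu_n+o(1)\lambda_n.
\end{aligned}\tag{6.2}$$

Let $n_0$ be the first level with $\|v_{n_0}\|_{C^2}>\delta$. By (6.1) and the first two lines of (6.2), it exists and
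$$n_0-k=(1+o(1))\chi2^k.$$
Since $\sigma<1/2$, the first and third lines give
$$\frac{\nu_{n+1}}{\lambda_{n+1}}\le\frac12\,\frac{\nu_n}{\lambda_n}+o(1).$$
The initial ratio is at most $e^{o(2^k)}$ by (6.1), and the number of steps is comparable to $2^k$. So $\nu_{n_0}=o(\lambda_{n_0})$. Hence $\Gamma_{n_0}$ has profile
$$H-y^2+o(1)\quad\text{in }C^2\tag{6.3}$$
for a constant $H\in[\delta/2,7\delta]$. It misses $\hat W$, because $\Gamma_{n_0-1}$ misses $\hat V_2$.

It remains to take a bounded number of further steps. Suppose $\Gamma_n\subset Y_n$ is a hook with profile (6.3), where $H\ge\delta/2$ is bounded. Both its endpoints lie on the flat curve $W$. By Rolle's theorem it has a point with $y=o(1)$, where $u(x)=H+o(1)$. So it passes to the right of $V_0$, and by (4.1) it crosses $V_0$ exactly twice.

Suppose that $\Gamma_n$ misses $\hat V_2$. Then $H\le u(\hat q_*)+o(1)$, and its central piece lies in $A_0$. By (2.2), on this piece
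$$y^2\le H-u(q_*)+o(1)\le\sigma^2\big(u(-p_*)+p_*^2\big)+o(1).$$
By the choice of $I^v$ in Remark 2.3, the piece lies in $\Psi_n(S_{n+1})$. Its preimage $\Gamma_{n+1}$ is a hook in $Y_{n+1}$ which misses $\hat W$. By item 1 of Lemma 3.7 it has profile (6.3), with $H$ replaced by $\sigma^{-2}H$.

The bound $H\le u(\hat q_*)+o(1)$ must fail after a number of steps depending only on $\delta$. So for some $m=n_0+O(1)$ the hook $\Gamma_m$ meets $\hat V_2$ and misses $\hat W$. By (6.3) it overshoots. ∎

## 7 Proof of the Main Theorem

**Theorem 7.1.** *For every $F\in\mathcal I$,*
$$\lim_{n\to\infty}\frac{\kappa_n(F)}{2^n}=\frac{\log b(F)}{\log\sigma}.$$

*Proof.* Level $m$ corresponds to generation $m-k+1$ below $K_{k-1}$. By Proposition 5.1, $\kappa_{k-1}\ge(1-o(1))\chi2^k$. By Propositions 6.1 and 4.4, $\kappa_{k-1}\le(1+o(1))\chi2^k$. Finally $\chi2^k=2^{k-1}\log b/\log\sigma$. ∎

*Proof of Theorem 1.1.* Suppose a block of depth $i$ in $\mathcal A_F$ is homeomorphic to a block of depth $j$ in $\mathcal A_G$. By Lemma 3.2 the homeomorphism matches their descendants in each generation. So $\kappa_{i+n}(F)=\kappa_{j+n}(G)$ for all $n\ge0$, and Theorem 7.1 gives
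$$2^i\log b(F)=2^j\log b(G).\tag{7.1}$$

The block of depth zero is the set of points of the attractor which have no arc as a neighbourhood. A homeomorphism $\mathcal A_F\to\mathcal A_G$ therefore preserves it. Then (7.1) with $i=j=0$ gives $b(F)=b(G)$.

For the second statement, a subcontinuum which is neither a point nor an arc contains a block. By Lemma 3.2 an embedding maps this block onto a block, and (7.1) applies again. ∎

*Proof of Corollary 1.2.* For small $b>0$ the map $H_{a(b),b}$ belongs to $\mathcal I$ and has average Jacobian $b$. So the first statement follows from Theorem 1.1.

For the second we use the description of logistic inverse limits by Barge and Ingram [BI]. Below the Feigenbaum parameter the inverse limit has finitely many arc components. At that parameter it has only three homeomorphism types of non-degenerate subcontinua. Above it, it contains a non-degenerate indecomposable continuum.

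None of these holds for $\mathcal A_F$ with $F\in\mathcal I$. By Lemma 3.2 the lines of its blocks are infinitely many distinct arc components. By (7.1) with $G=F$, blocks of different depths are not homeomorphic. By Lemma 3.2 again, each non-degenerate subcontinuum has a cut point, and so is decomposable. ∎
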